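\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\title{Maximal operators associated with planes of sublogarithmic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\rea}{\mathbb{R}}
\newcommand{\ma}{\mathcal{M}}
\newcommand{\na}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\Div}{Div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}{Conjecture}[section]

\begin{document}

\begin{abstract}
We show that a measurable subset of $\rea^d$ which contains a $k$-plane in every direction has positive measure once $k\geq(3+o(1))\log d/\log\log d$. The results of Bourgain and R.~Oberlin require $k$ to be at least a constant multiple of $\log d$. We also bound the associated maximal operator on $L^p$, in a range of $p$ which is asymptotically sharp when $k$ is large compared with the new threshold. The proof rests on a recursive entropy inequality.
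\end{abstract}

\maketitle

\section{Introduction}

Write $G(d,k)$ for the set of $k$-dimensional subspaces of $\rea^d$, equipped with its rotation invariant probability measure. We call a measurable $E\subset\rea^d$ a $(d,k)$ set if each $L\in G(d,k)$ has a translate lying in $E$. Besicovitch's construction gives $(d,1)$ sets of measure zero, and it is expected that there are no such examples for $k\geq2$.

The quantitative forms of this problem concern two operators. The first is
\[
\na^kf(L)=\sup_{a\in\rea^d}\int_{a+L}|f|,
\]
which will only be applied to functions supported on the unit ball. If
\begin{equation}\label{nbound}
\|\na^kf\|_{L^p(G(d,k))}\lesssim\|f\|_{L^p(\rea^d)}
\end{equation}
for some finite $p$, then $(d,k)$ sets have positive measure. Small balls show that (\ref{nbound}) requires $p\geq d/k$, and the following is a special case of Conjecture 1.1 in \cite{o1}.

\begin{conj}\label{conj}
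The bound (\ref{nbound}) holds whenever $2\leq k<d$ and $p>d/k$.
\end{conj}

For $0<\delta\leq\frac12$, let $U_\delta$ denote the $\delta$-neighborhood of a set $U$, and let $L_\delta(a)$ be the $\delta$-neighborhood of the disc $(a+L)\cap B(a,\frac12)$. The second operator is
\[
\ma^k_\delta f(L)=\sup_{a\in\rea^d}\frac1{|L_\delta(a)|}\int_{L_\delta(a)}|f|.
\]
An estimate
\begin{equation}\label{mbound}
\|\ma^k_\delta f\|_{L^p(G(d,k))}\lesssim\delta^{-\alpha/p}\|f\|_{L^p(\rea^d)}
\end{equation}
with $p$ finite forces $(d,k)$ sets to have Hausdorff dimension at least $d-\alpha$. See \cite{bg} and \cite{o1} for both implications.

Falconer \cite{fa} proved that $(d,k)$ sets have positive measure when $k>d/2$, and Bourgain \cite{bg} did so when $2^{k-1}+k\geq d$. In \cite{o1}, R.~Oberlin recast Bourgain's recursion in terms of the $x$-ray transform. With $k_{cr}(d)$ defined by $d=\frac73 2^{k_{cr}-2}+k_{cr}$, he obtained (\ref{nbound}) for
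\begin{equation}\label{oldrange}
p\geq\frac{d-1}{2+j},\qquad\text{provided that }0\leq j\leq k-4\text{ and }k-j>k_{cr}(d-j).
\end{equation}
In \cite{o2} he used the arithmetic method of Katz and Tao \cite{kt} to reach the dimension bound $d-(d-k)(1+\sqrt2)^{-k}$, and positive measure for
\begin{equation}\label{oldbest}
(1+\sqrt2)^{k-1}+k>d.
\end{equation}
The recent paper \cite{li} records (\ref{oldbest}) as the best known range. The Kakeya estimates of \cite{hrz} and \cite{za}, the low-dimensional results of Wang and Zahl \cite{wz}, and those announced in \cite{oa} all concern lines. They bear on the initial value of the recursion in \cite{bg} and \cite{o1}, which then divides $\alpha$ by a constant for each additional dimension. The Minkowski dimension bound of Pohoata and Zakharov \cite{pz} also improves geometrically with $k$. Over the $p$-adic numbers, Dhar \cite{dh} has proved positive measure for all $k\geq2$.

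We show that $k$ may grow more slowly than $\log d$.

\begin{thm}\label{thmn}
There are integers
\[
k_0(d)=(3+o(1))\frac{\log d}{\log\log d}\qquad(d\to\infty)
\]
such that (\ref{nbound}) holds whenever $k_0(d)<k<d$, $p\geq2$, and
\[
p>\frac{d-1}{k-k_0(d)}.
\]
In particular, every $(d,k)$ set with $k>k_0(d)$ has positive measure.
\end{thm}

This follows from a bound of the form (\ref{mbound}) in which $\alpha$ decays like a power of a factorial.

\begin{thm}\label{thmm}
There is a sequence of absolute constants $\gamma_l=l^{-(\frac13+o(1))l}$ such that (\ref{mbound}) holds when
\[
1\leq l<k<d,\qquad\alpha=2\gamma_l(d-k),\qquad p>\frac d{k-l}.
\]
\end{thm}

For large $d$, Theorem \ref{thmn} improves the range of $k$ in (\ref{oldrange}) and (\ref{oldbest}), and it improves the exponent in (\ref{oldrange}) for every $k\leq d/2$ to which (\ref{oldrange}) applies. If $k\leq d/2$ and $k/k_0(d)\to\infty$, for instance if $k$ is comparable to $\log d$, our exponent is within a factor $1+o(1)$ of the one in Conjecture \ref{conj}. Taking $l=k-1$ in Theorem \ref{thmm}, we find that the Hausdorff dimension of a $(d,k)$ set is at least
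\[
d-(d-k)\,k^{-(\frac13+o(1))k},
\]
where $o(1)\to0$ as $k\to\infty$, uniformly in $d$. These gains are asymptotic. Our constants are large, we obtain no new pairs $(d,k)$ in low dimensions, and the conjecture for fixed $k$ remains open.

The argument starts from the ``planiness'' phenomenon of \cite{klt}, \cite{bct}, and \cite{gu}: the planes through a typical point of a small set have their directions in a thin ellipsoid. The planes containing a given flat (affine subspace) determine a smaller ellipsoid. If two flats meet, the sum of their ellipsoids is therefore still thin. This is an algebraic condition, and we show that it persists when the flats are parallel. The passage to points at infinity is in the spirit of Dvir \cite{dv}. It follows that parallel flats share information about each of the remaining directions of the $k$-plane, of which there are nearly $k$. This lets us divide $\alpha$ by $k^{1-o(1)}$ at the cost of three dimensions. Conditionally independent copies are used in the manner of \cite{kt}; for earlier entropy formulations of Kakeya problems see \cite{gr} and \cite{pz}.

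In Section \ref{secrec} we state the recursive inequality and iterate it. The inequality is proved in Section \ref{seccov}. We deduce Theorems \ref{thmn} and \ref{thmm} in Section \ref{secmax}.

\section{A recursive entropy bound}\label{secrec}

If the random vector $X$ has conditional density $f_Y$ given $Y$, we put
\[
D(X\mid Y)=\E\log f_Y(X).
\]
This is the negative of the differential entropy, so it is large when $X$ is concentrated. We write $I$ for mutual information. We will use the chain rule, the data processing inequality, and the identity
\begin{equation}\label{mutual}
D(X\mid Y,Z)-D(X\mid Y)=I(X;Z\mid Y)\geq0;
\end{equation}
see \cite{ct}. For a positive definite matrix $R$, set
\[
\sigma(R)=-\tfrac12\log\det R.
\]
If the vector $M$ and the matrix $R$ are functions of $Y$, comparison with a Gaussian density gives
\begin{equation}\label{gauss}
D(X\mid Y)\geq\E\sigma(R)-\tfrac12\E\langle R^{-1}(X-M),X-M\rangle-O(1).
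\end{equation}
In particular $D(X\mid Y)\geq-O(1)$ when $\E|X|^2=O(1)$. We use this last fact without comment.

Fix $n\geq1$, which will later be $d-k$. By a \emph{random $k$-plane} we mean a random affine map $\phi(x)=b+Ax$ from $\rea^k$ to $\rea^n$ such that $(A,b)$ has Euclidean norm at most $1$ and has a density with $D(\phi):=D(A,b)<\infty$. Implicit constants may depend on $n$ and $k$, but never on the law of $\phi$.

Let $x$ be a standard Gaussian vector in $\rea^k$, and let $\Theta=(\theta_1,\dots,\theta_k)$ be an independent, uniformly distributed orthonormal basis. We call these, and some similar variables introduced below, \emph{auxiliary}. The auxiliary variables are jointly independent of $\phi$, and \emph{every $D$ and $I$ is understood to be conditioned on all of them}. Put $A_j=(A\theta_1,\dots,A\theta_j)$ and
\[
g_j=D(\phi(x)\mid A_j),\qquad u=D(A).
\]
Then $-O(1)\leq g_0\leq\dots\leq g_k=D(b\mid A)$ and $g_k+u=D(\phi)$. If $X$ and $Y$ are disjoint collections of the vectors $A\theta_i$, the chain rule gives
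\begin{equation}\label{columns}
D(X\mid Y)\leq u+O(1),\qquad D(\phi(y),X\mid Y)\leq D(\phi)+O(1)
\end{equation}
for any auxiliary point $y$ with $\E|y|^2=O(1)$.

In the application, $g_0$ measures the smallness of the union of a family of planes, and $u=O(1)$ because the directions are well distributed. Our goal is the following estimate.

\begin{prop}\label{propent}
There are constants $\gamma_k=k^{-(\frac13+o(1))k}$, independent of $n$, such that every random $k$-plane satisfies
\[
g_0\leq\gamma_kD(b\mid A)+3D(A)+O(1).
\]
\end{prop}

We first record Bourgain's recursion in this language. For $j<k$, let $x'$ be the auxiliary point obtained from $x$ by resampling its $\theta_{j+1}$ coordinate. Then $\phi(x')-\phi(x)$ is a multiple of $A\theta_{j+1}$ and $\log|x'-x|$ is integrable, so
\begin{equation}\label{double}
\begin{split}
2g_j\leq D(\phi(x),\phi(x')\mid A_j)&=D(\phi(x),A\theta_{j+1}\mid A_j)+O(1)\\
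&\leq g_{j+1}+u+O(1).
\end{split}
\end{equation}

Say that a polynomial $w(z)=\sum_{j=1}^kw_jz^j$ with nonnegative coefficients is \emph{$k$-admissible} if, for every $\epsilon\in(0,1)$, all random $k$-planes satisfy
\begin{equation}\label{adm}
g_0\leq\sum_jw_jg_j+u+\epsilon D(\phi)+O_\epsilon(1).
\end{equation}
By (\ref{double}), $z^3/8$ is $3$-admissible. Rescaling shows that (\ref{adm}) also holds for maps with $|(A,b)|\leq2+\beta$, with an additional error $O(\log(2+\beta))$. Whenever we apply (\ref{adm}) to conditional laws, $\beta$ will have bounded expectation, and this error will average to $O(1)$.

The recursive step is as follows.

\begin{prop}\label{proprec}
Suppose that $w$ is $l$-admissible, $w(1)\leq\frac18$, and $m\geq24$ is an integer. Then for $i\in\{0,3\}$ the polynomial
\[
T_iw(z)=\frac2m\,z^2w(z)+\Big(\frac2m+3w(1)\Big)2^{-i}z^{3+i}
\]
is $(l+m+2)$-admissible.
\end{prop}

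The additional $m$ dimensions must be present, but they do not enter the degree of $T_iw$. They can therefore be used again each time the inequality is applied.

\begin{proof}[Proof of Proposition \ref{propent}]
Let $c\geq2$ be an integer and $m=2^{14}c^3$. If $w(1)\leq\frac18$, then
\[
T_3w(1)\leq\tfrac12w(1)+\tfrac1{4m},\qquad T_3w(c)\leq\tfrac12w(c)+\tfrac12c^6.
\]
Starting from $z^3/8$ and applying $T_3$ a total of $\lceil\log_2m\rceil$ times, we obtain an admissible $w$ with $w(1)\leq1/m$ and $w(c)\leq c^6$.

Next apply $T_0$ six times. Since $mT_0w(1)\leq4mw(1)+2$, each of the six inputs has $w(1)\leq1706/m<\frac18$. At each of these steps
\[
T_0w(c)\leq\frac{2c^2}m\,w(c)+\frac{5120c^3}m\leq\frac{w(c)}{2c}+\frac12.
\]
We end with a $K$-admissible $w$ satisfying $w(c)\leq1$, and hence $w(1)\leq\frac12$. Here $K$ is at most an absolute constant times $c^3\log c$.

Suppose $k\geq K$ and $0\leq i\leq k-K$. Condition on $\Theta$, on $A_i$, and on the coordinates of $x$ other than those along $\theta_{i+1},\dots,\theta_{i+K}$. Regard $\phi(x)$ as an affine function of the remaining $K$ coordinates. Applying (\ref{adm}) to this function, averaging, and using (\ref{columns}), we get
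\[
g_i\leq\sum_jw_jg_{i+j}+e,\qquad e=u+\epsilon D(\phi)+O_\epsilon(1),
\]
where we may assume $e\geq0$. It follows by downward induction on $i$ that
\[
g_i\leq c^{\,i+K-k}\max(g_k,0)+2e,
\]
this being trivial for $i\geq k-K$. With $i=0$ and $\epsilon=\frac12c^{K-k}$ we obtain
\[
g_0\leq2c^{K-k}g_k+3u+O(1).
\]
For large $k$, take $c=\lfloor k^{1/3}/\log k\rfloor$, so that $K=o(k)$, and let $\gamma_k=2c^{K-k}$. For the remaining $k$, let $\gamma_k=1$.
\end{proof}

\section{The covariance method}\label{seccov}

We first observe that, to establish admissibility, it is enough to prove (\ref{adm}) for random planes whose density is at most $e^\Lambda$, where $\Lambda\geq1$, with $O(\epsilon\Lambda)$ in place of $\epsilon D(\phi)$. Indeed, let $f$ be the density of a general $\phi$ and let $N=\lceil\log^+f(\phi)\rceil$. Since $f$ has bounded support, $\E N\leq D(\phi)+O(1)$. Comparison with a geometric distribution shows that the Shannon entropy of $N$ satisfies $H(N)\leq\epsilon\E N+O_\epsilon(1)$. Given $N=i$ we may take $\Lambda=1+i-\log\pr(N=i)$, whose mean is $1+\E N+H(N)$. Finally, conditioning on $N$ increases each of $g_j$ and $u$ by an amount between $0$ and $H(N)$. Averaging over $N$ gives (\ref{adm}) with a constant multiple of $\epsilon$.

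Assume, then, that the density of $\phi$ is at most $e^\Lambda$. For a flat $F\subset\rea^k$, define
\[
M_F=\E\big[A\bigm|\phi|_F\big],\qquad
R_F=e^{-\Lambda}I_n+\E\big[(A-M_F)(A-M_F)^T\bigm|\phi|_F\big].
\]
These are given by integrals of the density over fibers, so they are jointly measurable in $F$ and $\phi$. We have $e^{-\Lambda}I_n\leq R_F\leq2I_n$. If $F\subset F'$, the law of total variance gives $\E[R_{F'}\mid\phi|_F]\leq R_F$, and so
\begin{equation}\label{trace}
\E\tr(R_F^{-1}R_{F'})\leq n.
\end{equation}
Since $R_{F'}\leq\tr(R_F^{-1}R_{F'})R_F$, Jensen's inequality yields
\begin{equation}\label{mono}
\E\sigma(S+R_{F'})\geq\E\sigma(S+R_F)-O(1)
\end{equation}
for any random symmetric matrix $0\leq S\leq2I_n$. In (\ref{trace}) and (\ref{mono}) the flats may depend on auxiliary variables.

Proposition \ref{proprec} will be derived from two lemmas. The first is our form of planiness.

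\begin{lem}\label{plany}
$\E\sigma(R_x)\geq\frac12g_0-O(1)$.
\end{lem}

The second says that, up to a small error, (\ref{mono}) remains true when a line through the point $x$ is replaced by a nearby parallel line. It is essential that the displacement $r$ does not depend on $\Lambda$.

\begin{lem}\label{parallel}
Let $k\geq2$ and $\epsilon>0$, and let $r>0$ be sufficiently small in terms of $n,k,\epsilon$. Let $\Lambda\geq1$, and suppose that symmetric matrices $e^{-\Lambda}I_n\leq R_F\leq2I_n$ are assigned, measurably and at random, to the points and lines $F$ of $\rea^k$. Let $x,\xi$ be standard Gaussian vectors and $v$ a uniform unit vector, independent of each other and of the assignment. Put $\ell=x+\rea v$, and assume that $\E\tr(R_x^{-1}R_\ell)\leq n$. Then
\[
\E\sigma(S+R_{\ell+r\xi})\geq\E\sigma(S+R_x)-\epsilon\Lambda-O_\epsilon(1)
\]
for every random symmetric matrix $0\leq S\leq2I_n$ such that $x\cdot v$ is independent of the collection $(S,\ell,v,\xi,(R_F)_F)$.
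\end{lem}

\begin{proof}[Proof of Proposition \ref{proprec}]
Let $k=l+m+2$. Fix $r\leq\epsilon$ so that Lemma \ref{parallel} applies in dimensions $k$ and $k-1$. We write $a\preceq a'$ for $a\leq a'+O(\epsilon\Lambda)+O_\epsilon(1)$, and we set
\[
J=g_3+u=O(\Lambda).
\]
Let $\xi,\xi'$ be new independent auxiliary standard Gaussian vectors, and put
\[
V=\spa(\theta_1,\theta_2),\qquad\tilde x=x+r\xi,\qquad P=\tilde x+V,\qquad P'=x+r\xi'+V.
\]
For fixed $x$ and $\Theta$, the quantity $D(\phi(x)\mid A_j)$ lies between $-O(\log(2+|x|))$ and $\Lambda+O(1)$. The laws of $x$ and $\tilde x$ differ by $O(r)$ in total variation. Hence
\begin{equation}\label{shift}
D(\phi(\tilde x)\mid A_j)\preceq g_j.
\end{equation}

Let $\phi'$ be a conditionally independent copy of $\phi$, given the auxiliary variables and $\phi|_{x+V}$. Thus $\phi'=\phi$ on $x+V$. The map $\phi'$ has the law of $\phi$ and is independent of the auxiliary variables. The conditional law of the pair $(\phi,\phi')$ depends on the auxiliary variables only through $x+V$. Write $R'_F$ for the matrices attached to $\phi'$, and set
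\[
S=R'_{P'},\qquad y'=\phi'(x+r\xi'),\qquad Z=(A_2,y').
\]
Note that $S$ is a function of $Z,x,\xi',\Theta$.

\medskip
\emph{Step 1: the matrix $S+R_P$ has small determinant.}
Let $\ell=x+\rea\theta_1$. Condition on $\theta_1$, and apply Lemma \ref{parallel} in $\theta_1^\perp$ with $v=\theta_2$ and the assignment $F\mapsto R_{F+\rea\theta_1}$. The trace hypothesis is (\ref{trace}). The independence hypothesis holds because $\phi'$ and $P'$ were constructed using $x$ only through $x+V$. We obtain
\[
\E\sigma(S+R_P)\succeq\E\sigma(S+R_\ell).
\]
Now $R_\ell=R'_\ell$ and $\ell+r\xi'\subset P'$. We use (\ref{mono}), then Lemma \ref{parallel} for $\phi'$ with $v=\theta_1$ and with $R'_\ell$ in the role of $S$, and then (\ref{mono}) again:
\[
\E\sigma(S+R_\ell)\succeq\E\sigma(R'_{\ell+r\xi'}+R'_\ell)\succeq\E\sigma(R'_x+R'_\ell)\succeq\E\sigma(R'_x).
\]
By Lemma \ref{plany}, we conclude that
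\begin{equation}\label{overlap}
\E\sigma(S+R_P)\succeq\tfrac12g_0.
\end{equation}

\medskip
\emph{Step 2: an observation which reveals little about $\phi$.}
Let $\theta$ be the unit vector along the component of $\xi'$ orthogonal to $V$. Then $(\theta_1,\theta_2,\theta)$ is a uniform frame independent of $x$. By conditional independence, and then by the change of variables used in (\ref{double}),
\begin{equation}\label{infoone}
\begin{split}
I(y';\phi\mid A_2)&\leq I(y';\phi(x)\mid A_2)=I(\phi(x+r\xi');\phi(x)\mid A_2)\\
&\preceq D(\phi(x),A\theta\mid A_2)\preceq J.
\end{split}
\end{equation}
The definition of $R_P$ gives, for each $i$,
\begin{equation}\label{variance}
\E\langle R_P^{-1}(A-M_P)\theta_i,(A-M_P)\theta_i\rangle\leq n.
\end{equation}
Since $M_P$ and $R_P$ are determined by $(A_2,\phi(\tilde x))$ and the auxiliary variables, (\ref{gauss}) and (\ref{shift}) imply
\begin{equation}\label{sizeS}
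\E\sigma(S)=\E\sigma(R_P)\preceq D(A\theta_3\mid A_2,\phi(\tilde x))\preceq D(A\theta_3,\phi(\tilde x)\mid A_2)\preceq J.
\end{equation}

Split the columns of $A\Theta$ outside $A_2$ into the blocks
\[
X=(A\theta_3,\dots,A\theta_{l+2}),\qquad Y=(A\theta_{l+3},\dots,A\theta_k).
\]
Let $W$ be an $n\times m$ standard Gaussian matrix independent of everything else. It is not regarded as auxiliary. Put
\[
\bar Y=Y+S^{1/2}W.
\]
Then $I(\bar Y;\phi\mid Z)=D(\bar Y\mid Z,\phi)-D(\bar Y\mid Z)\preceq m\E\sigma(S)$. Together with (\ref{infoone}) and (\ref{sizeS}), this gives
\begin{equation}\label{infotwo}
I(y',\bar Y;\phi\mid A_2)\preceq(m+1)J.
\end{equation}

\medskip
\emph{Step 3: the observation concentrates $\phi(\tilde x)$.}
Apply (\ref{gauss}) to each column of $\bar Y$, with $M=M_P\theta_i$ and $R=S+R_P$. The quadratic term is $O(1)$ by (\ref{variance}), since $(S+R_P)^{-1}$ is dominated by both $R_P^{-1}$ and $S^{-1}$. Summing over the $m$ columns and using (\ref{overlap}),
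\[
D(\bar Y\mid Z,\phi(\tilde x))\succeq\tfrac m2g_0.
\]
On the other hand $D(\bar Y\mid Z)\leq D(\bar Y\mid Z,W)=D(Y\mid Z)$. Two applications of (\ref{mutual}) now give
\begin{equation}\label{gain}
D(\phi(\tilde x)\mid Z,\bar Y)\succeq I(\phi(\tilde x);\bar Y\mid Z)\succeq\tfrac m2g_0-D(Y\mid Z).
\end{equation}

\medskip
\emph{Step 4: the hypothesis on $w$.}
Let $t\in\rea^l$ consist of the coordinates of $\xi$ along $\theta_3,\dots,\theta_{l+2}$. Write $\phi(\tilde x)=\psi(t)$, where $\psi$ is an affine map with linear part $rX$. Condition on $Z,\bar Y,x,\xi',\Theta$, and the other coordinates of $\xi$. The vector $t$ is still a standard Gaussian independent of $\psi$, so we may apply (\ref{adm}) to the conditional law of $\psi$, using a new auxiliary basis of $\rea^l$. After averaging, the result is
\begin{equation}\label{induct}
g_0^*\leq\sum_jw_jg_j^*+u^*+\epsilon D^*+O_\epsilon(1),
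\end{equation}
where $g_j^*,u^*,D^*$ denote the averaged quantities for $\psi$.

Here $g_0^*$ is the left side of (\ref{gain}). The new basis, transported to the span of $\theta_3,\dots,\theta_{l+2}$ and preceded by $\theta_1,\theta_2$, is a uniform frame independent of $\tilde x$. By (\ref{mutual}) and (\ref{infotwo}), removing the conditioning on $(y',\bar Y)$ changes $g_j^*$ and $D^*$ by $\preceq(m+1)J$. Thus (\ref{shift}) and (\ref{columns}) give
\[
g_j^*\preceq g_{j+2}+(m+1)J,\qquad D^*\preceq D(\phi)+(m+1)J=O(\Lambda).
\]
Next, $\bar Y$ and $X$ are conditionally independent given $(Z,Y)$, so that
\[
u^*=D(rX\mid Z,\bar Y)\preceq D(X\mid Z,Y).
\]
By (\ref{infoone}) and (\ref{columns}),
\[
u^*+D(Y\mid Z)\preceq D(X,Y\mid Z)\preceq u+J.
\]
Substituting these estimates and (\ref{gain}) into (\ref{induct}), we arrive at
\[
\tfrac m2g_0\preceq\sum_jw_jg_{j+2}+\big((m+1)w(1)+1\big)J+u.
\]
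With $a=\frac2m+3w(1)$, it follows that
\[
g_0\preceq\frac2m\sum_jw_jg_{j+2}+a(g_3+u)+\frac2m\,u.
\]
Finally, (\ref{double}) gives $g_3\preceq2^{-i}g_{3+i}+u$. The total coefficient of $u$ is then $2a+\frac2m=\frac6m+6w(1)\leq1$, and so $T_iw$ is admissible.
\end{proof}

To prove Lemma \ref{plany} we use Serre's inequality \cite[Theorem 2.3]{se}, which serves here in place of a multilinear Kakeya estimate. If $N\geq2$ and $Q$ is a smooth, compactly supported field of positive semidefinite symmetric $N\times N$ matrices on $\rea^N$, it states that
\begin{equation}\label{serre}
\int_{\rea^N}(\det Q)^{\frac1{N-1}}\lesssim\|\Div Q\|^{\frac N{N-1}},
\end{equation}
where the divergence is taken row by row and $\|\cdot\|$ is total mass. By truncation, mollification, and Fatou's lemma, (\ref{serre}) extends to integrable $Q$ whose divergence is a finite measure.

\begin{proof}[Proof of Lemma \ref{plany}]
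Let $N=k+n$, let $\omega$ be the standard Gaussian density on $\rea^k$, and let $q\lesssim e^\Lambda$ be the joint density of $(x,\phi(x))$. Put
\[
\mathbf A=\begin{pmatrix}I_k\\A\end{pmatrix},\qquad
Q(x,y)=q(x,y)\,\E[\mathbf A\mathbf A^T\mid\phi(x)=y].
\]
For a test function $h$ on $\rea^N$, integration by parts in $x$ gives
\[
\int Q\nabla h=\E\int\omega(x)\,\mathbf A\nabla_x\big[h(x,\phi(x))\big]\,dx
=-\E\int h(x,\phi(x))\,\mathbf A\nabla\omega(x)\,dx.
\]
Hence $\|\Div Q\|\lesssim1$. Taking a Schur complement, $\det Q=q^N\det\Sigma$, where $\Sigma=R_x-e^{-\Lambda}I_n$. Thus (\ref{serre}) says that $\E(q\det\Sigma)^{1/(N-1)}\lesssim1$, with $q$ evaluated at $(x,\phi(x))$. Since $\det R_x\leq\det\Sigma+O(e^{-\Lambda})$, the same bound holds with $R_x$ in place of $\Sigma$. By Jensen's inequality,
\[
\E\log q\leq2\E\sigma(R_x)+O(1).
\]
The left side equals $g_0+O(1)$.
\end{proof}

For Lemma \ref{parallel}, we divide the lines of a $2$-plane into classes which behave like the irreducible components of a variety: if $\det(S+R_{\ell'})$ is small for a fair proportion of the lines $\ell'$ in a class, it is small for all of them. We then show that a fair proportion of the class of $\ell+r\xi$ crosses $\ell$ at typical points.

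\begin{proof}[Proof of Lemma \ref{parallel}]
Let $\eta>0$ be small. Condition on the assignment, on $\Pi=\spa(v,\xi)$, and on the component of $x$ orthogonal to $\Pi$. Identify $x+\Pi$ with $\rea^2$, so that $x$ becomes a standard Gaussian in $\rea^2$, independent of $(v,\xi)$. The vector $v$ is uniform on the circle, and the law of $|\xi|$ is unchanged. After discarding an event of probability at most $\eta$, we may assume that the conditional expectation of $\tr(R_x^{-1}R_\ell)$ is at most $n/\eta$. Let $\mu$ be the law of the line $\ell$ in $\rea^2$, and put $\tilde\ell=\ell+r\xi$.

\medskip
\emph{Step 1: the classes.}
Let $\mathbf m(R)$ be the vector of all minors of $R$, including the empty minor $1$. For $0\leq S\leq2I_n$, the quantity $\det(S+R)$ is a linear functional of $\mathbf m(R)$, of norm $O(1)$. For a measurable set $\Gamma$ of lines, let $\mathcal K(\Gamma)$ be the closed convex hull of the ball $B(0,e^{-n\Lambda})$ and the vectors $\pm\mathbf m(R_{\ell'})$, $\ell'\in\Gamma$. Let $c_\eta\in(0,1)$ be a constant depending only on $\eta$, to be fixed in Step 3. Call $\Gamma$ \emph{stable} if
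\[
|\mathcal K(\Gamma')|\geq e^{-\eta\Lambda}|\mathcal K(\Gamma)|
\qquad\text{whenever }\Gamma'\subset\Gamma\text{ and }\mu(\Gamma')\geq c_\eta\mu(\Gamma)^2.
\]
For such $\Gamma'$, John's ellipsoid theorem gives $\mathcal K(\Gamma)\subset O(e^{\eta\Lambda})\mathcal K(\Gamma')$. As $\det(S+R_{\ell'})\geq e^{-n\Lambda}$ for every line $\ell'$, it follows that
\begin{equation}\label{stable}
\inf_{\ell'\in\Gamma}\sigma(S+R_{\ell'})\geq\inf_{\ell'\in\Gamma'}\sigma(S+R_{\ell'})-\eta\Lambda-O(1)
\end{equation}
for all $0\leq S\leq2I_n$.

The numbers $\log|\mathcal K(\Gamma)|$ lie in an interval of length $O(\Lambda)$. If we start from any set and repeatedly pass to a subset which violates stability, we must therefore stop within $O(1/\eta)$ steps. So every set of measure at least $\eta$ has a stable subset of measure at least $\mu_0$, where $\mu_0>0$ depends only on $n$ and $\eta$. Removing such subsets one at a time, we obtain at most $1/\mu_0$ disjoint stable sets, each of measure at least $\mu_0$, which cover all lines outside a set of measure $\eta$. These are the classes.

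\medskip
\emph{Step 2: many lines from the class of $\tilde\ell$ pass through $x$.}
For a class $\Gamma$, let $f_\Gamma(y)$ be the proportion of unit vectors $v'$ with $y+\rea v'\in\Gamma$. Set $\kappa=n/(\eta^3\mu_0)$. We claim that, if $r$ is small enough in terms of $n,k,\eta$, the following hold simultaneously with probability at least $1-8\eta$:
\begin{enumerate}
\item[(i)] $|x|\leq1/\eta$;
\item[(ii)] $\tilde\ell$ belongs to a class $\Gamma$, and $f_\Gamma(x+r\xi)\geq3\eta\mu(\Gamma)$;
\item[(iii)] $|f_\Gamma(x+r\xi)-f_\Gamma(x)|\leq\eta\mu_0$ for every class $\Gamma$;
\item[(iv)] $R_{x+\rea v'}\leq\kappa R_x$ for all but a proportion $\eta\mu_0$ of the unit vectors $v'$.
\end{enumerate}
By Markov's inequality, (i) and (iv) each fail with probability at most $\eta$. For each class,
\[
\pr\big(\ell\in\Gamma,\ f_\Gamma(x)<3\eta\mu(\Gamma)\big)
=\E\big[f_\Gamma(x);\ f_\Gamma(x)<3\eta\mu(\Gamma)\big]\leq3\eta\mu(\Gamma).
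\]
The laws of $(x,v)$ and $(x+r\xi,v)$ differ by $O(r)$ in total variation, so (ii) fails with probability at most $4\eta+O(r)\leq5\eta$.

For (iii), recall that the planar $x$-ray transform $\mathcal X$ satisfies
\[
\|\mathcal Xg\|_2^2=C\int|\hat g(\zeta)|^2|\zeta|^{-1}\,d\zeta
\]
by Plancherel's theorem. Hence $\|\mathcal X(g(\cdot-h)-g)\|_2^2\lesssim|h|\,\|g\|_2^2$. On $B(0,2/\eta)$, the function $f_\Gamma$ is obtained by applying $\mathcal X^*$ to the characteristic function of the lines of $\Gamma$ which meet that ball. By duality,
\[
\int_{|y|\leq1/\eta}|f_\Gamma(y+h)-f_\Gamma(y)|^2\,dy\lesssim|h|/\eta\qquad(|h|\leq1).
\]
There are at most $1/\mu_0$ classes, so for small $r$ the probability that (i) holds and (iii) fails is at most $\eta$. This proves the claim.

\medskip
\emph{Step 3: comparison.}
Now condition also on $(\ell,v,\xi)$. Outside an event of probability $8\sqrt\eta$, properties (i)--(iv) hold for all $x\in\ell$ except for a set of Gaussian measure at most $\sqrt\eta$. Fix such a triple, and let $\Gamma$ be the class of $\tilde\ell$. Fix $S$ as well; by hypothesis, this does not change the distribution of $x$ on $\ell$.

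Let $\bar\sigma$ be the mean of $\sigma(S+R_x)$ over $x\in\ell$. All values $\sigma(S+R_F)$ lie in an interval of length $2n\Lambda$. By Markov's inequality,
\begin{equation}\label{typical}
\sigma(S+R_x)\geq\bar\sigma-8n\sqrt\eta\,\Lambda
\end{equation}
on a subset of $\ell$ of Gaussian measure at least $2\sqrt\eta$. So there is a set $\Omega\subset\ell$ of length at least $\sqrt\eta$ on which (\ref{typical}) and (i)--(iv) all hold. Put
\[
\Gamma'=\big\{\ell'\in\Gamma:\ \sigma(S+R_{\ell'})\geq\bar\sigma-8n\sqrt\eta\,\Lambda-\tfrac n2\log\kappa\big\}.
\]
By (ii)--(iv) and (\ref{typical}), a proportion at least $\eta\mu(\Gamma)$ of the lines through each point of $\Omega$ belong to $\Gamma'$. Parametrize lines by their intersection with $\ell$ and their angle $\vartheta$ with $\ell$. By (i), the density of $\mu$ in these coordinates is $\gtrsim e^{-1/\eta^2}|\sin\vartheta|$ over $\Omega$. Therefore
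\[
\mu(\Gamma')\gtrsim e^{-1/\eta^2}\sqrt\eta\,\big(\eta\mu(\Gamma)\big)^2,
\]
with an absolute implicit constant. We fix $c_\eta$ so that this reads $\mu(\Gamma')\geq c_\eta\mu(\Gamma)^2$. Then (\ref{stable}) gives
\[
\sigma(S+R_{\tilde\ell})\geq\bar\sigma-O(\sqrt\eta\,\Lambda)-O_\eta(1).
\]
On the discarded events, of total probability $O(\sqrt\eta)$, we have $\sigma(S+R_{\tilde\ell})\geq\bar\sigma-2n\Lambda$. The lemma follows on taking expectations and choosing $\eta$ small in terms of $n$ and $\epsilon$.
\end{proof}

\section{The maximal operator bounds}\label{secmax}

For a subspace $M$, let $\xi_M$ denote a standard Gaussian vector in $M$. Proposition \ref{propent} applies directly to sets which contain most of a plane in many directions.

\begin{lem}\label{thick}
Let $U\subset\rea^{l+n}$ be open. Suppose that $\sup_a\pr(a+\xi_M\in U)>\frac34$ for a set of $M\in G(l+n,l)$ of measure at least $\frac14$. Then $|U_\delta|\gtrsim\delta^{2\gamma_ln}$ for $0<\delta\leq\frac12$.
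\end{lem}

\begin{proof}
The probability is lower semicontinuous in $(a,M)$, so suitable points $a$ can be chosen measurably from a countable dense set. Let $\eta$ be a small constant. After a rotation, we may assume that the given subspaces include the graphs of a set $\mathcal A$ of $n\times l$ matrices of norm at most $\eta$, with $|\mathcal A|\gtrsim1$. Put
\[
U'=(U+\eta\mathbb Z^{l+n})\cap B(0,1/\eta),
\]
so that $|U'_\delta|\lesssim|U_\delta|$. Reduce each $a$ modulo the lattice. The plane $a+M$ is then the graph of a map $x\mapsto b_0(A)+Ax$ with $|b_0(A)|=O(\eta)$. The laws of $a+\xi_M$ and $(x,b_0(A)+Ax)$ differ by $O(\eta)$ in total variation, so the latter point lies in $U'$ with probability at least $\frac12$.

Take $A$ uniform in $\mathcal A$ and $b$ uniform in $B(b_0(A),\delta)$. This is a random $l$-plane with $D(A)=O(1)$ and $D(b\mid A)=n\log(1/\delta)+O(1)$. By Proposition \ref{propent},
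\[
g_0\leq\gamma_ln\log(1/\delta)+O(1).
\]
On the other hand, $(x,\phi(x))\in U'_\delta$ with probability at least $\frac12$, and we may assume $|U'_\delta|\leq1$. Let $q$ be the density of $(x,\phi(x))$. Let $q'$ be the average of the uniform density on $U'_\delta$ and the standard Gaussian density. Then
\[
g_0+O(1)=\int q\log q\geq\int q\log q'\geq\tfrac12\log\frac1{|U'_\delta|}-O(1).
\]
The two estimates for $g_0$ give the lemma.
\end{proof}

A set which fills only a small part of a plane can be brought into this situation by integrating out some directions. We combine the two-ends idea of Wolff \cite{wo} with the standard energy argument for projections; see \cite[Chapters 4 and 5]{mt}. For a subspace $V$ and $y\in V^\perp$, write $F_V(y)=\int_{y+V}F$.

\begin{lem}\label{project}
Let $1\leq l<s<k$ with $l,k$ integers. There is $c>0$ with the following property. Suppose that $0\leq F\leq1$ is supported on a unit ball in $\rea^k$ and that $\int F\geq\lambda>0$. Put $\rho=c\lambda^{1/(k-s)}$. Then
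\[
\sup_{a\in V^\perp}\pr\big(F_V(a+\rho\,\xi_{V^\perp})>\rho^{k-l}\big)>\tfrac34
\]
for a set of $V\in G(k,k-l)$ of measure at least $\frac12$.
\end{lem}

\begin{proof}
Choose a ball $B$, of radius $r$, for which $r^{-s}\int_BF$ is at least half of its supremum over all balls. Then $r^k\gtrsim\int_BF\geq\frac12\lambda r^s$, so $r\gtrsim\lambda^{1/(k-s)}$. Rescale $B$ to the unit ball, and normalize $F\chi_B$ to obtain a probability measure $\nu$. It satisfies $\nu(B(z,t))\leq2t^s$ for all $z$ and $t$. Fix $0<\beta<\min(1,s-l)$. The $(l+\beta)$-energy of $\nu$ is $O(1)$, and so
\[
\int_{G(k,k-l)}\int_{V^\perp}|\hat\nu(\zeta)|^2|\zeta|^\beta\,d\zeta\,dV
=C\int_{\rea^k}|\hat\nu(\zeta)|^2|\zeta|^{l+\beta-k}\,d\zeta\lesssim1.
\]
Thus, for at least half of the $V$, the density $q$ of the projection of $\nu$ to $V^\perp$ satisfies
\[
\|q\|_2\lesssim1,\qquad\|q(\cdot+h)-q\|_2^2\lesssim|h|^\beta.
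\]
Since $q$ has integral $1$ and is supported on the unit ball, the first bound gives $|\{q\geq2c_1\}|\geq c_1$ for a constant $c_1>0$. The second gives
\[
\int\E|q(a+t\xi_{V^\perp})-q(a)|^2\,da\lesssim t^\beta.
\]
Hence, whenever $t$ is below a small constant, some $a$ has $\pr(q(a+t\xi_{V^\perp})>c_1)>\frac34$. Take $t=\rho/r$ and undo the rescaling. Where $q>c_1$ we have
\[
F_V\gtrsim\lambda r^{s-l}\gtrsim\lambda^{(k-l)/(k-s)},
\]
so $F_V>\rho^{k-l}$ there if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmm}]
Choose $s\in(l,k)$ with $p_0=d/(k-s)<p$. By interpolation with the trivial $L^\infty$ bound, it suffices to show that
\begin{equation}\label{weak}
|E|\gtrsim\tau\lambda^{p_0}\delta^\alpha
\end{equation}
for measurable $E\subset\rea^d$ and $0<\lambda<1$, where $\tau$ is the measure of $\{\ma^k_\delta\chi_E>\lambda\}$. By the usual random rotation argument, we may assume $\tau\geq\frac12$. Indeed, a union of $\lceil1/\tau\rceil$ independent random rotations of $E$ has measure at most $2|E|/\tau$, while the expected measure of its level set is at least $1-e^{-1}$.

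Let $F(z)=|E\cap B(z,2\delta)|/|B(z,2\delta)|$. If $\ma^k_\delta\chi_E(L)>\lambda$, then by Fubini's theorem $F$ has integral $\gtrsim\lambda$ over a disc of radius $\frac12$ parallel to $L$. We apply Lemma \ref{project} on each such disc, with a common value $\rho\leq1$ comparable to $\lambda^{1/(k-s)}$. For $V\in G(d,k-l)$, let
\[
U^V=\{y\in V^\perp:F_V(y)>\rho^{k-l}\}.
\]
This set is open, because $F$ is continuous and nonnegative. For at least a quarter of the pairs $V\subset L$, the subspace $M=L\cap V^\perp$ satisfies
\[
\sup_a\pr(a+\rho\,\xi_M\in U^V)>\tfrac34.
\]
By Fubini's theorem, we may fix $V$ so that this holds for at least a quarter of the $l$-dimensional subspaces $M$ of $V^\perp$. Lemma \ref{thick}, applied to $\rho^{-1}U^V$ with $n=d-k$, gives
\[
|U^V_\delta|\geq|U^V_{\rho\delta}|\gtrsim\rho^{d-k+l}\delta^\alpha.
\]
Finally, let $F^*(z)=|E\cap B(z,3\delta)|/|B(z,2\delta)|$. This function dominates every translate of $F$ by a vector of length at most $\delta$, so $F^*_V>\rho^{k-l}$ on $U^V_\delta$. Therefore
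\[
|E|\gtrsim\int F^*\geq\rho^{k-l}|U^V_\delta|\gtrsim\rho^d\delta^\alpha\gtrsim\lambda^{p_0}\delta^\alpha,
\]
which is (\ref{weak}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmn}]
We use Bourgain's $L^2$ argument in the form given in \cite[Proposition 3.1]{o1}: if $k,p\geq2$ and (\ref{mbound}) holds for the pair $(d-1,k-1)$ with some $\alpha<1$, then (\ref{nbound}) holds for $(d,k)$ with the same $p$.

Let $l$ be the least positive integer with $2d\gamma_l\leq1$, and put $k_0(d)=l+1$. Since $\log(1/\gamma_l)=(\frac13+o(1))\,l\log l$, we have $k_0(d)=(3+o(1))\log d/\log\log d$. If $k>k_0(d)$, then $l<k-1$. Theorem \ref{thmm} gives (\ref{mbound}) for $(d-1,k-1)$ with $\alpha=2\gamma_l(d-k)<1$ and every $p>(d-1)/(k-k_0(d))$, and the theorem follows.
\end{proof}

\end{document}
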